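\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\og}{\mathring{g}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title[Controllability of the Einstein Equations]{Exact Boundary Controllability of the\\ Einstein Vacuum Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Einstein vacuum equations are exactly controllable from a timelike boundary.
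(a) Near any real-analytic vacuum spacetime, arbitrary initial and final solutions of the constraint equations are joined by a vacuum metric, provided that no light ray stays in the domain for the whole control time and that a topological condition holds.
The data need not be analytic or symmetric, and the condition on light rays is sharp.
(b) Near any smooth vacuum spacetime, the same condition on light rays gives controllability up to finitely many parameters.
(c) If the boundary may move freely, then arbitrarily large data on a ball can be joined, as long as each can be contracted to a point without meeting a singularity.
\end{abstract}

\maketitle

\section{Introduction}

This article shows that the gravitational field in a bounded region can be brought exactly from one prescribed state to another by acting on its boundary.
The results have four main features:
\begin{enumerate}
\item[(I)] They concern the \emph{full nonlinear Einstein vacuum equations}, without symmetry, in any spatial dimension $n\geq3$.
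\item[(II)] The reference spacetime may be \emph{strongly curved and time-dependent}, with a \emph{moving boundary}.
\item[(III)] The control time is the \emph{optimal} one, given by the geometric control condition.
\item[(IV)] They lead to a controllability theorem for \emph{large data}.
\end{enumerate}

\subsection{Background}

\subsubsection{Waves on Time-Dependent Geometries}

Russell \cite{Rus} controlled the wave equation from the whole boundary by extending the data and letting the wave escape.
Littman \cite{Lit} combined this idea with propagation of singularities.
For general control regions, Bardos, Lebeau, and Rauch \cite{BLR} identified the sharp \emph{geometric control condition} (GCC): every light ray must meet the control region.
This condition leaves a finite-dimensional obstruction, which has to be removed by unique continuation.

Shao \cite{Sha} used Carleman estimates to control linear waves with general coefficients on moving domains in Minkowski spacetime.
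He named time-dependent geometries and nonlinear equations as further goals.
Jena and Shao \cite{JS} then treated linear waves on Lorentzian manifolds with small curvature.
Liao, L\"u, and Zhang \cite{LLZ} recently showed that the finite-dimensional obstruction can really occur for smooth time-dependent coefficients.

For quasilinear equations, there is an extensive theory in one spatial dimension \cite{LR}.
In higher dimensions, controllability is known near equilibria under multiplier-type conditions; see Zhou and Lei \cite{ZL} and Yao \cite{Yao}.
Among geometric equations, wave maps on the circle were treated by Krieger and Xiang \cite{KX}.

\subsubsection{The Einstein Equations}

The two goals named in \cite{Sha} meet in the Einstein equations, where the time-dependent geometry is the unknown.
Fix $n\geq3$ and $\Lambda\in\R$.
Let $\bar\Omega$ be a compact connected $n$-manifold with interior $\Omega$ and nonempty smooth boundary, and set $\mc U:=[0,T]\times\bar\Omega$.

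\begin{definition}
A \emph{vacuum cylinder} is a Lorentzian metric $g$ on $\mc U$ such that $dt$ and $\partial_t$ are timelike and
\[
\Ric(g)=\Lambda g .
\]
We write $\mc D_-[g]$ and $\mc D_+[g]$ for the pairs $(\gamma,k)$ of first and second fundamental forms of $\{t=0\}$ and $\{t=T\}$.
A \emph{data set} is a Riemannian metric $\gamma$ and a symmetric $2$-tensor $k$ on $\bar\Omega$ that satisfy the constraint equations
\begin{equation}\label{eq.constraints}
R(\gamma)-|k|^2+(\tr k)^2=(n-1)\Lambda,\qquad \operatorname{div}k-d\tr k=0 .
\end{equation}
\end{definition}

The product form of $\mc U$ is only a parametrization.
In particular, every generalized timelike cylinder of \cite{Sha}, cut between two times, is a vacuum cylinder.

\begin{problem}\label{prb}
Given data sets $\mc D_\pm$, is there a vacuum cylinder $g$ with $\mc D_\pm[g]=\mc D_\pm$?
\end{problem}

As in \cite{Rus}, the control is read off from the solution.
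The metrics in Theorem \ref{thm.main} below solve a quasilinear wave system, and one can take their Dirichlet traces as the controls.

Problem \ref{prb} does not reduce to the control of that wave system.
A general boundary control violates the gauge condition.
The violation then travels into the domain, and the resulting metric is not vacuum.
Moreover, unique continuation for the linearized Einstein equations can hold only modulo diffeomorphisms.

The closest earlier results are gluing theorems.
Corvino \cite{Cor}, Corvino and Schoen \cite{CS}, and Chru\'sciel and Delay \cite{CD} glue solutions along spacelike hypersurfaces; see also \cite{Czi,MOT}.
Aretakis, Czimek, and Rodnianski \cite{ACR} glue along null hypersurfaces.
Problem \ref{prb} asks for gluing in the timelike direction.
Solvability of the linearized equations with sources was studied by Hintz \cite{Hin}.
We are not aware of an earlier exact controllability theorem for the Einstein equations.

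\subsection{The Main Results}

Fix an integer $m>\frac n2+3$.
Data sets are measured in $H^m(\Omega)\times H^{m-1}(\Omega)$, and metrics in the norm
\[
|u|_m:=\sum_{i=0}^m\ \sup_{0\leq t\leq T}\|\partial_t^iu(t)\|_{H^{m-i}(\Omega)} .
\]

\begin{definition}
A \emph{background} is a smooth vacuum cylinder $\og$ that extends as a vacuum metric to an open manifold containing $\mc U$.
\begin{itemize}
\item It is \emph{analytic} if the extension can be chosen real-analytic in some atlas.
The function $t$ and the boundary of $\mc U$ need only be smooth.
\item It satisfies the \emph{GCC} if no null geodesic contained in $\mc U$ joins $\{t=0\}$ to $\{t=T\}$.
\item It is \emph{exactly controllable} if there are $\varepsilon_0,C>0$ with the following property.
For any data sets $\mc D_\pm$ within distance $\varepsilon\leq\varepsilon_0$ of $\mc D_\pm[\og]$, there is a vacuum cylinder $g$ with
\begin{equation}\label{eq.goal}
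\mc D_-[g]=\mc D_-,\qquad \mc D_+[g]=\mc D_+,\qquad |g-\og|_m\leq C\varepsilon .
\end{equation}
\end{itemize}
\end{definition}

\subsubsection{A Preliminary Result for Smooth Backgrounds}

The first theorem assumes nothing but the GCC.

\begin{theorem}\label{thm.smooth}
Let $\og$ be a background satisfying the GCC.
There is an integer $d\geq0$ such that each data set $\mc D_+$ near $\mc D_+[\og]$ lies in a smooth $d$-parameter family of data sets with the following property.
For every data set $\mc D_-$ near $\mc D_-[\og]$, some vacuum cylinder near $\og$ joins $\mc D_-$ to a member of this family.
\end{theorem}

\subsubsection{Exact Controllability}

The main theorem removes these parameters.

\begin{theorem}\label{thm.main}
Let $\og$ be an analytic background satisfying the GCC.
Assume one of the following:
\begin{enumerate}
\item[(a)] $\partial\Omega$ is connected, and $\pi_1(\partial\Omega)\to\pi_1(\bar\Omega)$ is surjective.
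\item[(b)] $\og$ has no nonzero Killing field on any open subset of $\mc U$.
\end{enumerate}
Then $\og$ is exactly controllable.
\end{theorem}

Condition (a) holds for balls, and for handlebodies when $n=3$.
Only the background is analytic: the data sets are arbitrary nearby solutions of \eqref{eq.constraints}.
Thus the theorem applies to such cylinders in the Minkowski, Kerr, (anti-)de Sitter, and Kasner spacetimes whenever the GCC holds.
Apart from rays that touch the boundary, the GCC is also necessary.

\begin{theorem}\label{thm.sharp}
Suppose that a null geodesic of a background $\og$ joins $\{t=0\}$ to $\{t=T\}$ within $[0,T]\times\Omega$.
Then $\og$ is not exactly controllable.
\end{theorem}

In the setting of \cite{Sha}, we obtain for the Einstein equations the timespan found there for linear waves.

\begin{corollary}\label{thm.mink}
Consider a generalized timelike cylinder $\bigcup_\tau\{\tau\}\times\Omega_\tau$ in Minkowski spacetime whose closed cross-sections are diffeomorphic to a ball.
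Suppose that for some $x_0\in\R^n$,
\[
\tau_+-\tau_->R_++R_-,\qquad R_\pm:=\sup_{y\in\Omega_{\tau_\pm}}|y-x_0| .
\]
Then its portion $\tau_-\leq t\leq\tau_+$ is exactly controllable.
A static cylinder over a convex domain $\Omega$ is exactly controllable if $T>\operatorname{diam}\Omega$,  and it is not if $T<\operatorname{diam}\Omega$.
\end{corollary}

\begin{remark}
Some hypothesis like (a) or (b) is needed.
On a spherical shell in Minkowski spacetime, the linearized mass \cite{AD} is conserved whatever happens at the boundary.
Hence \eqref{eq.goal} cannot hold with flat initial data and Schwarzschild final data of small mass.
\end{remark}

\subsubsection{Large Data}

Now let $\Lambda=0$, and let $\bar\Omega$ be the closed unit ball $\bar B$.
A \emph{contracting} ($-$) or \emph{expanding} ($+$) \emph{vacuum cone} is a vacuum metric on
\[
\{(t,x)\in\R^{1+n}\mid 0\leq\pm t\leq1,\ |x|\leq|t|\}
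\]
that is the restriction of a smooth Lorentzian metric on a neighborhood.
We require $dt$, and the closed straight segments from the vertex to the base $\{t=\pm1\}$, to be timelike.

\begin{theorem}\label{thm.large}
Let $\mc D_-$ be the data on the base of any contracting vacuum cone, and let $\mc D_+$ be the data on the base of any expanding vacuum cone.
Then for every $r\geq2$, there is a $C^r$ vacuum cylinder $g$ with $\mc D_\pm[g]=\mc D_\pm$.
\end{theorem}

Here there is no assumption of smallness, analyticity, or nontrapping, and the two data sets may come from unrelated spacetimes.
For example, a spacelike ball in a stationary region is the base of cones of both types, since it can be shrunk slowly along the timelike Killing flow.
Thus any two such balls can be joined.
The price is a large motion of the boundary: the cylinder we construct has a narrow neck.
Up to regularity, the cone hypothesis is necessary for reaching flat data; see Remark \ref{rmk.converse}.

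\subsubsection{Ideas of the Proof}

We work in wave gauge and embed $\bar\Omega$ in a closed manifold.
\begin{itemize}
\item We act by finitely many \emph{impulses} outside $\Omega$, restoring the constraints in a collar after each one.
The impulses are so frequent that no gauge violation has time to cross the collar.

\item By the GCC, repeated cutoffs remove all high frequencies, in the spirit of \cite{Lit,BLR}.
We show that the compact remainder is norm-continuous in the metric at $\og$.
This allows a Schauder argument with no loss of derivatives.
(For stability of observability under time-independent perturbations, see \cite{BDL}.)

\item An obstruction to controllability is a linearized gravitational wave that is pure gauge outside the cylinder.
We show that it is microlocally pure gauge along every light ray, and hence analytic modulo gauge.
Following Nomizu's continuation of Killing fields \cite{Nom}, we then continue the gauge vector field across $\Omega$.
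\end{itemize}

\subsubsection{Other Directions}

Our controls act on the whole lateral boundary, whereas those of \cite{Sha} act on part of it.
Partial control of the Einstein equations remains open, as does the question of whether $d>0$ can be forced in Theorem \ref{thm.smooth} when $\Omega$ is a ball.
Also, our metrics have any prescribed finite regularity, but we do not obtain $C^\infty$ metrics from $C^\infty$ data.

\subsection{Outline of the Paper}

\begin{itemize}
\item Section \ref{sec.prelim} sets up the reduced equations and solves the constraints in a collar.
\item Section \ref{sec.high} proves linear controllability up to finite codimension, uniformly in the metric.
\item Section \ref{sec.uc} proves unique continuation modulo gauge.
\item Section \ref{sec.nonlinear} proves Theorems \ref{thm.smooth} and \ref{thm.main}.
\item Section \ref{sec.app} proves Theorem \ref{thm.sharp}, Corollary \ref{thm.mink}, and Theorem \ref{thm.large}.
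\end{itemize}

\section{Preliminaries}\label{sec.prelim}

\subsection{The Geometric Setting}

Embed $\bar\Omega$ in a closed $n$-manifold $S$.
We may regard $\og$ as a Lorentzian metric on $\R\times S$, with $dt$ timelike, that is vacuum on an open set $\mc V\supseteq\mc U$.
To see this, extend $t$ and $\partial_t$ to a neighborhood of $\mc U$, and then extend the lapse, shift, and spatial metric.
In the analytic case, we take $\og$ analytic on $\mc V$.

By adding thin collars to $\Omega$, choose smooth domains
\[
\Omega\Subset\Omega_1\Subset\Omega_2,\qquad [0,T]\times\bar\Omega_2\subseteq\mc V .
\]
If the GCC holds, then by compactness we can arrange that no null geodesic stays in $\bar\Omega_2$ for all $0\leq t\leq T$.
We also fix:
\begin{itemize}
\item a cutoff $\chi\in C_c^\infty(\Omega_1)$ with $\chi=1$ near $\bar\Omega$;
\item times $0=t_0<\dots<t_J=T$, so closely spaced that no causal curve crosses $\Omega_1\setminus\Omega$ or $\Omega_2\setminus\Omega_1$ within one interval $[t_j,t_{j+1}]$.
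We require this for all metrics uniformly close to $\og$.
\end{itemize}

For a tensor field $u$, write $u[t]:=(u,\partial_tu)|_t$.
Set $\mc H^s:=H^s\times H^{s-1}$, over $S$ unless another domain is shown, and
\[
\mc H^s_{\mathrm{ext}}:=\{U\in\mc H^s\mid U|_\Omega=0\}.
\]

\subsection{The Reduced Equations}

Let $\nabla$, $\Box$, and $R_{\alpha\mu\beta\nu}$ denote the connection, wave operator, and curvature of $\og$.
For symmetric $2$-tensors $u$ and one-forms $X$, define
\begin{align*}
(P_gu)_{\alpha\beta}&:=g^{\mu\nu}\nabla_\mu\nabla_\nu u_{\alpha\beta}+2R_{\alpha\mu\beta\nu}u^{\mu\nu},
& Q_gX&:=g^{\mu\nu}\nabla_\mu\nabla_\nu X+\Lambda X,\\
(\delta u)_\beta&:=\nabla^\mu u_{\mu\beta}-\tfrac12\nabla_\beta\tr u,
& (\mc KX)_{\alpha\beta}&:=\nabla_\alpha X_\beta+\nabla_\beta X_\alpha .
\end{align*}
Here $g^{\mu\nu}$ is the inverse of $g$, and all other contractions use $\og$.
Put $P:=P_{\og}$ and $Q:=Q_{\og}$.
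On $\mc V$, the linearized Einstein equations are $(P-\mc K\delta)u=0$, and
\begin{equation}\label{eq.identities}
\delta\mc K=Q,\qquad P\mc K=\mc KQ,\qquad \delta P=Q\delta .
\end{equation}
We also recall that if $\psi=\mc KX$, then
\begin{equation}\label{eq.prolong}
\nabla_\alpha\nabla_\beta X_\gamma=\tfrac12(\nabla_\alpha\psi_{\beta\gamma}+\nabla_\beta\psi_{\alpha\gamma}-\nabla_\gamma\psi_{\alpha\beta})+(R\ast X)_{\alpha\beta\gamma},
\end{equation}
where the last term is a contraction of the curvature with $X$.

For $g=\og+h$, the wave gauge one-form is
\[
\Upsilon_\beta:=g^{\mu\nu}(\nabla_\mu h_{\nu\beta}-\tfrac12\nabla_\beta h_{\mu\nu}).
\]
On $\mc V$, the reduced equations
$2\Ric(g)_{\alpha\beta}-2\Lambda g_{\alpha\beta}=\nabla^g_\alpha\Upsilon_\beta+\nabla^g_\beta\Upsilon_\alpha$ take the form
\begin{equation}\label{eq.reduced}
P_gh+\mc N(h,\nabla h)=0,
\end{equation}
where $\mc N$ is smooth and vanishes to second order at zero.
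We cut $\mc N$ off outside a neighborhood of $[0,T]\times\bar\Omega_2$, so that \eqref{eq.reduced} makes sense on $[0,T]\times S$.

Eliminating $\partial_t^2h$ by \eqref{eq.reduced}, we can write $\Upsilon[t]=\mc C_t(h[t])$.
The map $\mc C_t$ is local, and it is smooth from a neighborhood of zero in $\mc H^m$ to $\mc H^{m-1}$.
We split it as
\[
\mc C_t(U)=C_tU+\mc Q_t(U),\qquad \|\mc Q_t(U)\|_{\mc H^{m-1}}\lesssim\|U\|_{\mc H^m}^2 .
\]
The linear differential operator $C_t$ is determined by $C_tu[t]=(\delta u)[t]$ when $Pu=0$.
We abbreviate the subscript $t_j$ by $j$.

We use three standard facts about this reduction \cite{CB,Rin}, valid for small $h$ over $\bar\Omega_2$.
\begin{enumerate}
\item[(R1)] $\mc C_t(U)=0$ if and only if $\Upsilon$ vanishes on the slice and the induced pair $(\gamma,k)$ satisfies \eqref{eq.constraints}.

\item[(R2)] A data set on $\Omega$ within distance $\varepsilon$ of that of $\og$ is induced by some $U\in\mc H^m(\Omega)$ with $\mc C_t(U)=0$ and $\|U\|\lesssim\varepsilon$.
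(Keep the lapse and shift of $\og$, and solve $\Upsilon=0$ for their time derivatives.)

\item[(R3)] If \eqref{eq.reduced} holds, then $\Upsilon$ solves a linear homogeneous wave equation for $g$.
The metric $g$ is vacuum on any open set where $\Upsilon=0$.
\end{enumerate}

\subsection{Restoring the Constraints}

Let $\nu$ be the future unit normal to the slices, and let $\check\psi:=\psi-\frac12(\tr\psi)\og$.
The pairings
\[
\omega_t(\psi,u):=\int_{\{t\}\times S}\big(\langle\check\psi,\nabla_\nu u\rangle-\langle\nabla_\nu\check\psi,u\rangle\big),\qquad
\omega_t(X,Y):=\int_{\{t\}\times S}\big(\langle X,\nabla_\nu Y\rangle-\langle\nabla_\nu X,Y\rangle\big)
\]
identify the dual of $\mc H^s$ with $\mc H^{1-s}$.
They are conserved for solutions of $P$ and of $Q$ respectively, as long as one of the two solutions is supported in $\mc V$.
If $Pu=0$, $QX=0$, and $X[t]$ is supported in $\bar\Omega_2$, then
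\begin{equation}\label{eq.adjoint}
\omega_t(\mc KX,u)=-2\,\omega_t(X,\delta u).
\end{equation}
Indeed, let $\theta$ be a smooth function of time that rises from $0$ to $1$ near $t$.
By \eqref{eq.identities},
\[
\int\langle(\mc KX)^\vee,P(\theta u)\rangle=-2\int\langle X,Q\delta(\theta u)\rangle=-2\int\langle X,Q(\theta\delta u)\rangle,
\]
since $[\delta,\theta]u$ has compact support and $QX=0$.
Green's formula turns this into \eqref{eq.adjoint}.

Thus the adjoint of $C_t$ is $X[t]\mapsto-\frac12(\mc KX)[t]$, as in Moncrief's work \cite{Mon}.
The next lemma is a version of the duality argument of \cite{Cor,CD}.

\begin{lemma}\label{thm.repair}
Let $t\in[0,T]$.
\begin{enumerate}
\item[(i)] The map $C_t:\mc H^m(\Omega)\to\mc H^{m-1}(\Omega)$ is onto.
\item[(ii)] There is a bounded operator
\[
B_t:\{G\in\mc H^{m-1}(\Omega_2)\mid G|_\Omega=0\}\to\mc H^m_{\mathrm{ext}}
\]
such that $C_tB_tG=G$ on $\Omega_2$.
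\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), let $D:=S\setminus\bar\Omega$.
By duality and \eqref{eq.adjoint}, it suffices to show that
\begin{equation}\label{eq.korn}
\|X[t]\|_{\mc H^{2-m}(D)}\lesssim\|(\mc KX)[t]\|_{\mc H^{1-m}(D)}
\end{equation}
for all data $X[t]$ on $D$ that vanish outside $\bar\Omega_2$.
We use Ne\v cas's inequality \cite{Nec}: on a smooth bounded domain, and for each integer $s$,
\[
\|w\|_{H^{s+1}}\lesssim\|\partial_xw\|_{H^s}+\|w\|_{H^s}.
\]
Let $\mathbf X:=(X,\nabla X)|_t$.
By this inequality, the left side of \eqref{eq.korn} is comparable to $\|\mathbf X\|_{H^{1-m}(D)}$.
By \eqref{eq.prolong}, each first spatial derivative of $\mathbf X$ is a smooth linear combination of components of $\mathbf X$ and of $(\nabla\mc KX)|_t$.
Therefore
\[
\|\mathbf X\|_{H^{1-m}(D)}\lesssim\|(\mc KX)[t]\|_{\mc H^{1-m}(D)}+\|\mathbf X\|_{H^{-m}(D)} .
\]
If $(\mc KX)[t]=0$ on $D$, then $\mathbf X$ is parallel for a smooth connection.
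Since every component of $D$ meets $S\setminus\bar\Omega_2$, this forces $\mathbf X=0$.
A compactness argument now removes the last term and gives \eqref{eq.korn}.

For (i), repeat the proof with $D=S$ and with $X[t]$ supported in $\bar\Omega$.
\end{proof}

\section{High-Frequency Estimates}\label{sec.high}

In Sections \ref{sec.high}--\ref{sec.nonlinear}, we assume the GCC.

\subsection{Frozen Equations}

We allow tensor fields on $[0,T]\times S$ to jump at the times $t_j$.
Define
\[
\|h\|:=\max_j\sum_{i=0}^2\|\partial_t^ih\|_{L^\infty((t_j,t_{j+1});H^{m-i})},\qquad
\mc B_\rho:=\{h\mid\|h\|\leq\rho\}.
\]
We give $\mc B_\rho$ the topology of $C^0H^{m-1}\cap C^1H^{m-2}$ on each closed slab $[t_j,t_{j+1}]\times S$.
It is then compact and convex.

Let $\rho$ be small, $h\in\mc B_\rho$, and $g=\og+h$.
On each slab, the Cauchy problem for $P_g$ is well posed, with
\begin{equation}\label{eq.energy}
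\sup_t\|u[t]\|_{\mc H^m}\lesssim\|u[s]\|_{\mc H^m}+\|P_gu\|_{L^1H^{m-1}}
\end{equation}
uniformly in $h$; see \cite{Tay}.
The same holds for $Q_g$ with $m-1$ in place of $m$.
Let $\mc S_h(t,s)$ and $\mc S'_h(t,s)$ be the corresponding propagators on $\mc H^m$ and $\mc H^{m-1}$.

\begin{definition}
A uniformly bounded family $(A_h)_{h\in\mc B_\rho}$ of operators between Hilbert spaces is \emph{admissible} if:
\begin{itemize}
\item $A_{h_i}U_i\wto A_hU$ whenever $h_i\to h$ in $\mc B_\rho$ and $U_i\wto U$;
\item $A_hU\to A_0U$ as $\|h\|\to0$, for each fixed $U$.
\end{itemize}
It is \emph{negligible} if in addition $A_{h_i}U_i\to0$ whenever $\|h_i\|\to0$ and $U_i\wto0$.
We write $A_h\equiv A_h'$ if the difference is negligible.
\end{definition}

The propagators are admissible.
The first property follows by passing to the limit in the equation and using uniqueness.
The second follows from \eqref{eq.energy} for smooth $U$, and then by density.

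Sums and products of admissible families are admissible, as are inverses that are uniformly bounded.
A product of admissible families is negligible if one factor is.
A fixed compact operator is negligible.

\begin{lemma}\label{thm.norm}
If $E_h$ is negligible, then $E_0$ is compact and $\|E_h-E_0\|\to0$ as $\|h\|\to0$.
\end{lemma}

\begin{proof}
For compactness, take $h_i=0$ in the definition.
Next, let $\|h_i\|\to0$, and let $U_i$ be unit vectors.
Along a subsequence, $U_i\wto U$.
Then $E_{h_i}(U_i-U)$, $E_0(U_i-U)$, and $(E_{h_i}-E_0)U$ all tend to zero.
\end{proof}

\subsection{Propagation}

In the next two proofs, $s$ and $t$ lie in one slab.
We consider sequences, with the index suppressed, such that
\[
\|h\|\to0,\qquad P_gu=0,\qquad u[s]\wto0\ \text{ in }\mc H^m .
\]
Then $\|u\|$ is bounded, and by compactness $u\to0$ in $C^0H^{m-1}\cap C^1H^{m-2}$.

\begin{lemma}\label{thm.gauge}
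We have $C_t\mc S_h(t,s)\equiv\mc S'_h(t,s)C_s$ and $C_t\chi\equiv\chi C_t$.
\end{lemma}

\begin{proof}
Commuting derivatives shows that $Q_g\delta u-\delta P_gu$ consists of terms $\nabla h\ast\nabla^2u$ and terms of order at most one in $u$.
This holds on the whole slab, also where $\og$ is not vacuum.
Hence $Q_g\delta u\to0$ in $L^1H^{m-2}$.
Moreover, $(\delta u)[t]=C_tu[t]+O(\|h\|)$ in $\mc H^{m-1}$, and likewise at time $s$.
The energy estimate for $Q_g$ gives the first claim.
The second holds because $[C_t,\chi]$ is of lower order, and hence compact.
\end{proof}

Let $\Psi^r$ denote the classical pseudodifferential operators of order $r$ on $S$ that depend smoothly on $t$.
We complexify the bundles when using them.
Let $\Sigma$ be the set of nonzero $\og$-null covectors $\tau\,dt+\xi\cdot dx$ over $[0,T]\times S$.
For each $\xi\neq0$ there are two distinct values of $\tau$.
So any smooth function $a$ on $\Sigma$ that is homogeneous of degree zero can be written uniquely as
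\[
a=a_0(t,x,\xi)+i\tau\,a_1(t,x,\xi).
\]
Choose $A_0\in\Psi^0$ and $A_1\in\Psi^{-1}$ with scalar principal symbols $a_0$ and $a_1$, and put $A:=A_0+A_1\partial_t$.
Define the bounded operator $\mathbf A(t)$ on $\mc H^m$ by $\mathbf A(t)u[t]=(Au)[t]$ when $Pu=0$.

The following is a form of Egorov's theorem that is uniform in the metric.

\begin{lemma}\label{thm.egorov}
If $a$ is constant along null bicharacteristics, then
\[
\mathbf A(t)\mc S_h(t,s)\equiv\mc S_h(t,s)\mathbf A(s).
\]
\end{lemma}

\begin{proof}
Let $\hat P_h:=(g^{tt})^{-1}P_g$.
We claim that $\hat P_hAu=[\hat P_h,A]u$ tends to zero in $L^1H^{m-1}$.

The commutator $[\hat P_0,A]$ lies in $\Psi^1+\Psi^0\partial_t+\Psi^{-1}\partial_t^2$.
Its principal symbol is a Poisson bracket, which is quadratic in $\tau$ and vanishes on $\Sigma$.
Therefore
\[
[\hat P_0,A]\in\Psi^{-1}\hat P_0+\Psi^0+\Psi^{-1}\partial_t .
\]
Since $\hat P_0u=(\hat P_0-\hat P_h)u=O(\|h\|)$ in $L^\infty H^{m-2}$, we get $[\hat P_0,A]u\to0$ in $L^\infty H^{m-1}$.

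Next, $\hat P_h-\hat P_0$ is a finite sum of terms $eD$.
Here $e$ is a scalar function with $\|e\|\lesssim\|h\|$.
The operator $D$ is smooth and of order at most two, has scalar second-order part, and contains at most one time derivative.
We expand
\[
[eD,A]u=e[D,A]u+[e,A_0]Du+[e,A_1]\partial_tDu-A_1\big((\partial_te)Du\big).
\]
The first and last terms are $O(\|h\|)$ in $L^\infty H^{m-1}$.
The same holds for the other two, because
\[
\|[e,A_l]w\|_{H^{m-1}}\lesssim\|e\|_{H^m}\|w\|_{H^{m-2-l}},\qquad l=0,1 .
\]
This is the usual commutator estimate \cite[Chapter 3]{Tay}.
Indeed, the commutator of $A_l$ with the paraproduct $T_e$ has order $-l-1$, while $e-T_e$ maps $L^\infty$ to $H^m$, and $H^{m-3}\subseteq L^\infty$.
The claim follows.

Finally, $(Au)[t]=\mathbf A(t)u[t]+O(\|h\|)$ in $\mc H^m$, and likewise at time $s$.
Now apply \eqref{eq.energy}.
\end{proof}

\begin{proposition}\label{thm.kill}
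The family
\[
M_h:=\chi\,\mc S_h(t_0,t_1)\,\chi\,\mc S_h(t_1,t_2)\,\chi\cdots\chi\,\mc S_h(t_{J-1},t_J)\,\chi
\]
is negligible on $\mc H^m$.
\end{proposition}

\begin{proof}
Each null geodesic lies outside $\supp\chi$ at some time $t_j$, since otherwise it would stay in $\bar\Omega_2$.
The space of null geodesics is compact.
So there is a partition of unity $1=\sum_{j=0}^Ja^{(j)}$ on $\Sigma$, by functions as in Lemma \ref{thm.egorov}, with $a^{(j)}=0$ over a neighborhood of $\{t_j\}\times\supp\chi$.
By the symbol calculus, the operators
\[
I-\sum_j\mathbf A^{(j)}(T),\qquad[\mathbf A^{(j)}(t),\chi],\qquad\chi\mathbf A^{(j)}(t_j)
\]
are compact on $\mc H^m$.
Thus $M_h\equiv\sum_jM_h\mathbf A^{(j)}(T)$.
In the $j$-th term, use Lemma \ref{thm.egorov} to move $\mathbf A^{(j)}$ to the left until it meets the cutoff at time $t_j$.
That term is then negligible.
\end{proof}

\subsection{The Linear Control Problem}

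A \emph{control} is a sequence $W=(W_0,\dots,W_{J-1})$ in $\mc H^m_{\mathrm{ext}}$.
Write $U_j^-$ and $U_j^+$ for the Cauchy data just before and just after $t_j$.
Given $q_j\in\mc H^{m-1}_{\mathrm{ext}}$, we impose the jump rule
\begin{equation}\label{eq.jump}
U_j^+=U_j^-+W_j+B_j\big(\chi C_jU_j^--C_j(U_j^-+W_j)+q_j\big),\qquad0\leq j<J .
\end{equation}
The argument of $B_j$ is understood to be restricted to $\Omega_2$, and it vanishes on $\Omega$.
By Lemma \ref{thm.repair},
\begin{equation}\label{eq.jump2}
U_j^+=U_j^-\ \text{ on }\Omega,\qquad C_jU_j^+=\chi C_jU_j^-+q_j\ \text{ on }\Omega_2 .
\end{equation}

In the \emph{linear problem}, we take
\[
q_j=0,\qquad U_0^-=0,\qquad U_{j+1}^-=\mc S_h(t_{j+1},t_j)U_j^+ .
\]
Let $Z$ be the kernel of $C_J$ in $\mc H^m(\Omega)$, and let $\Pi$ be the orthogonal projection onto $Z$.
Define the admissible family
\[
\mc A_hW:=\Pi(U_J^-|_\Omega).
\]

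\begin{proposition}\label{thm.linear}
The range $Z_0$ of $\mc A_0$ is closed and has finite codimension in $Z$.
Let $\Pi_0$ be the orthogonal projection of $\mc H^m(\Omega)$ onto $Z_0$.
For small $\rho$, there is an admissible family $\mc R_h$ such that $\Pi_0\mc A_h\mc R_h=I$ on $Z_0$.
\end{proposition}

\begin{proof}
Let $V\in Z$.
By Lemma \ref{thm.repair}(ii), $V$ has an extension $\tilde V\in\mc H^m$, bounded and linear in $V$, with $C_J\tilde V=0$ on $\Omega_2$.
Define backward in time
\[
V_J:=\chi\tilde V,\qquad V_j^+:=\mc S_h(t_j,t_{j+1})V_{j+1},\qquad V_j:=\chi V_j^+,\qquad W_j:=V_j^+-V_j .
\]
We regard these as admissible families of operators applied to $V$, and we set $\mc T_hV:=W$.

We have $C_JV_J=[C_J,\chi]\tilde V\equiv0$.
By Lemma \ref{thm.gauge} and backward induction,
\[
C_jV_j^+\equiv C_jV_j\equiv C_jW_j\equiv0 .
\]
Proposition \ref{thm.kill} gives $V_0\equiv0=U_0^-$.
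If $U_j^-\equiv V_j$, then the $B_j$-term in \eqref{eq.jump} is negligible.
Hence $U_j^+\equiv V_j^+$, and so $U_{j+1}^-\equiv V_{j+1}$.
It follows that
\[
\mc A_h\mc T_h=I+E_h,\qquad E_h\equiv0 .
\]
Since $E_0$ is compact, the claims about $Z_0$ follow.

Let $\mc R$ be a bounded right inverse of $\mc A_0$ on $Z_0$, and set $\mc T'_h:=\mc T_h-\mc R\Pi_0E_0$.
On $Z_0$,
\[
\Pi_0\mc A_h\mc T'_h=I+\Pi_0(E_h-E_0)-\Pi_0(\mc A_h-\mc A_0)\mc R\Pi_0E_0 .
\]
Both error terms tend to zero in norm as $\|h\|\to0$.
For the first, this is Lemma \ref{thm.norm}.
For the second, note that $\mc A_h\to\mc A_0$ strongly and that $E_0$ is compact.
We can therefore take $\mc R_h:=\mc T'_h(\Pi_0\mc A_h\mc T'_h)^{-1}$.
\end{proof}

\section{Unique Continuation Modulo Gauge}\label{sec.uc}

\begin{proposition}\label{thm.uc}
Under the hypotheses of Theorem \ref{thm.main}, we have $Z_0=Z$.
\end{proposition}

We use two classical facts about the analytic wavefront set $WF_A$.
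Let $D$ be a square system of differential operators with analytic coefficients.
\begin{enumerate}
\item[(A1)] If the principal symbol of $D$ is invertible at $\zeta$ and $\zeta\notin WF_A(Dw)$, then $\zeta\notin WF_A(w)$ \cite{SKK}.
\item[(A2)] If the principal symbol of $D$ is $\og^{\mu\nu}\zeta_\mu\zeta_\nu$ times the identity and $Dw=0$, then $WF_A(w)$ is a union of maximal null bicharacteristics.
See \cite{Hor} for scalar equations and \cite{SKK,KS} for systems.
\end{enumerate}

For the proof, let $V\in Z$ be orthogonal to $Z_0$.
Define the functional
\[
\ell_J(U):=\langle U|_\Omega,V\rangle_{\mc H^m(\Omega)},\qquad U\in\mc H^m,
\]
which is supported in $\bar\Omega$.
We will show that $V=0$.

\subsection{The Dual Solutions}

Take $h=0$.
Call $(U_j^+)$ a \emph{chain} if
\[
U_j^+=U_j^-\ \text{ on }\Omega,\qquad C_jU_j^+=0\ \text{ on }\Omega_2,
\]
where $U_0^-=0$ and $U_{j+1}^-=\mc S_0(t_{j+1},t_j)U_j^+$.

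By \eqref{eq.identities} and finite speed of propagation, $C_jU_j^+=0$ on $\Omega_2$ implies $\chi C_{j+1}U_{j+1}^-=0$.
So by \eqref{eq.jump2}, every solution of the linear problem is a chain.
Conversely, every chain solves the linear problem with $W_j=U_j^+-U_j^-$.
A chain given up to some index can be completed by taking the remaining $W_j$ to be zero.
By our choice of $V$, we have $\ell_J(U_J^-)=0$ for every chain.

We claim that there are bounded functionals $\ell_j$ on $\mc H^m$ and $y_j$ on $\mc H^{m-1}$, supported in $\bar\Omega$ and $\bar\Omega_2$ respectively, such that
\begin{equation}\label{eq.dual}
\ell_{j+1}\circ\mc S_0(t_{j+1},t_j)=\ell_j+y_j\circ C_j,\qquad\ell_j(U_j^-)=0\ \text{ for every chain}.
\end{equation}
Suppose that $\ell_{j+1}$ has been found.
By Lemma \ref{thm.repair}(ii), the map
\[
U\mapsto(U|_\Omega,\,C_jU|_{\Omega_2})
\]
has the closed range $\{(U',G)\mid G|_\Omega=C_jU'\}$.
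Any $U$ in its kernel occurs as $U_j^+$ in a chain that vanishes before $t_j$.
Thus $\ell_{j+1}\circ\mc S_0(t_{j+1},t_j)$ vanishes on this kernel.
The closed range theorem gives the first identity in \eqref{eq.dual}.
Evaluating it at $U_j^+$ gives the second.

Let $\psi_j$ be the distributional solution of $P\psi_j=0$ whose data at $t_j$ represent $\ell_j$ through $\omega_{t_j}$.
On $[t_j,t_{j+1}]$, the field $\psi_{j+1}$ is supported over $\bar\Omega_1$, so the pairing is conserved.
By \eqref{eq.dual} and \eqref{eq.adjoint}, there are solutions $X_j$ of $QX_j=0$ such that
\[
w_j:=\psi_{j+1}-\psi_j-\mc KX_j
\]
has zero Cauchy data at $t_j$.
Since $Pw_j=0$ on $\mc V$, we conclude:
\begin{equation}\label{eq.vanish}
w_j=0\ \text{ near }\{t_j\}\times\bar\Omega_2,\qquad\psi_j=0\ \text{ near }\{t_j\}\times(S\setminus\bar\Omega).
\end{equation}

\subsection{Analyticity Modulo Gauge}

\begin{lemma}\label{thm.analytic}
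Near each point $z\in\{T\}\times\Omega_1$, we can write $\psi_J=\mc KY+\alpha$, where $Y$ is a distributional one-form and $\alpha$ is analytic.
\end{lemma}

\begin{proof}
By \eqref{eq.vanish}, we may assume $z\in\{T\}\times\bar\Omega$.
We first show that for every nonzero covector $\zeta$ at $z$, there is a one-form $X_\zeta$ with
\begin{equation}\label{eq.micro}
\zeta\notin WF_A(\psi_J-\mc KX_\zeta).
\end{equation}
If $\zeta$ is not null, then $X_\zeta=0$ works, by (A1).

If $\zeta$ is null, follow its geodesic into the past.
By the GCC and our choice of the $t_j$, there is a largest $i<J$ for which the geodesic lies outside $\bar\Omega$ at time $t_i$.
It stays in $\bar\Omega_1$ for $t_i\leq t\leq T$.
By \eqref{eq.vanish}, each of $\psi_i,w_i,\dots,w_{J-1}$ vanishes near some point of this segment.
By (A2), none of them has $\zeta$ in its analytic wavefront set.
Summing them proves \eqref{eq.micro}, with $X_\zeta=X_i+\dots+X_{J-1}$.

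In analytic coordinates about $z$, let $\mc K^\dagger$ be the Euclidean adjoint of $\mc K$.
The symbol of $\mc K$ is injective, so $\mc K^\dagger\mc K$ is an analytic elliptic system.
Solve $\mc K^\dagger\mc KY=\mc K^\dagger\psi_J$ near $z$, and put $\alpha:=\psi_J-\mc KY$.
For each $\zeta$, we have
\[
\mc K^\dagger\mc K(Y-X_\zeta)=\mc K^\dagger(\psi_J-\mc KX_\zeta).
\]
By \eqref{eq.micro} and (A1), $\zeta\notin WF_A(Y-X_\zeta)$, and hence $\zeta\notin WF_A(\alpha)$.
Thus $\alpha$ is analytic near $z$.
\end{proof}

\subsection{Continuation of the Gauge}

Consider germs of solutions $X$ of
\begin{equation}\label{eq.potential}
\mc KX=\psi_J .
\end{equation}
Let $O$ be an analytic coordinate ball on which Lemma \ref{thm.analytic} holds.
We claim that a germ at any $z_0\in O$ extends uniquely to a solution on $O$.

After subtracting $Y$, we may replace $\psi_J$ by $\alpha$.
By \eqref{eq.prolong}, the pair $(X,\nabla X)$ then satisfies a linear system with analytic coefficients and source, which prescribes all of its first derivatives.
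In particular, $X$ is smooth near $z_0$.
Integrating this system along segments from $z_0$ extends $X$ to an analytic one-form on $O$.
The analytic tensor $\mc KX-\alpha$ vanishes near $z_0$, and hence on $O$.
Uniqueness follows from the same system.

Consequently, the germs of solutions of \eqref{eq.potential} form a covering space over $\{T\}\times\Omega_1$.
By \eqref{eq.vanish}, it has the section $X=0$ over the collar $\Omega_1\setminus\bar\Omega$.
This section extends to $\Omega_1$:
\begin{itemize}
\item In case (a), the collar is connected, and its fundamental group maps onto $\pi_1(\Omega_1)$.
So the monodromy fixes the zero germ.
\item In case (b), two germs at the same point differ by a Killing field, so the covering has only one sheet.
\end{itemize}

We obtain a solution $X$ of \eqref{eq.potential} near $\{T\}\times S$ that vanishes near $\{T\}\times(S\setminus\bar\Omega)$.
By \eqref{eq.identities}, we have $\mc KQX=P\psi_J=0$.
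So $QX$ is a Killing field that vanishes on an open set, and therefore $QX=0$.
Thus $X$ has Cauchy data $X[T]$, supported in $\bar\Omega$.
Since $\psi_J[T]\in\mc H^{1-m}$, repeated use of \eqref{eq.prolong} shows that $X[T]\in\mc H^{2-m}$.

By \eqref{eq.adjoint}, it follows that $\ell_J=y\circ C_J$ for a bounded functional $y$ on $\mc H^{m-1}$ supported in $\bar\Omega$.
Evaluate this at an extension of $V$.
Since $C_JV=0$ on $\Omega$, we get $\|V\|^2=0$.
This proves Proposition \ref{thm.uc}.\qed

\section{The Nonlinear Problem}\label{sec.nonlinear}

We prove Theorems \ref{thm.smooth} and \ref{thm.main} together.
Let $\mc D_\pm$ be within distance $\varepsilon$ of $\mc D_\pm[\og]$, and let $U_\pm\in\mc H^m(\Omega)$ be the Cauchy data given by (R2).

\subsection{The Fixed Point}

We first extend $U_-$ to data $U_\ast\in\mc H^m$ with
\begin{equation}\label{eq.initial}
\|U_\ast\|_{\mc H^m}\lesssim\varepsilon,\qquad\mc C_0(U_\ast)=0\ \text{ on }\Omega_2 .
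\end{equation}
To do so, take any extension $\tilde U$ of size $O(\varepsilon)$, and look for $U_\ast=\tilde U+B_0G$.
On $\Omega_2$, the map
\[
G\mapsto-C_0\tilde U-\mc Q_0(\tilde U+B_0G)
\]
preserves the condition $G|_\Omega=0$, because $\mc C_0(U_-)=0$.
It is a contraction on a ball of radius $O(\varepsilon)$, and its fixed point gives \eqref{eq.initial}.

With the convention $h[t_0^-]:=U_\ast$, define the compact convex set
\[
\mc B'_\rho:=\{h\in\mc B_\rho\mid h[t_j^+]=h[t_j^-]\text{ on }\Omega\text{ for }0\leq j<J\}.
\]
If $\rho$ is a large multiple of $\varepsilon$, then this set contains the solution of $Ph=0$ with data $U_\ast$.
For $h\in\mc B'_\rho$, set
\[
q_j:=\chi\mc Q_j(h[t_j^-])-\mc Q_j(h[t_j^+])\in\mc H^{m-1}_{\mathrm{ext}} .
\]
Given a control $W$, solve
\[
P_{\og+h}u=-\mc N(h,\nabla h)
\]
on successive slabs, starting from $U_0^-=U_\ast$ and using the jump rule \eqref{eq.jump}.
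By linearity and \eqref{eq.energy},
\[
\Pi_0(U_J^-|_\Omega)=\Pi_0\mc A_hW+f_h,\qquad\|f_h\|\lesssim\varepsilon+\rho^2,
\]
where $f_h$ is the value for $W=0$.
Using Proposition \ref{thm.linear}, choose $W:=\mc R_h(\Pi_0U_+-f_h)$.
The resulting solution $\Phi(h):=u$ satisfies
\begin{equation}\label{eq.endpoint}
\Pi_0(u[T]|_\Omega)=\Pi_0U_+,\qquad\|u\|\leq C_\ast(\varepsilon+\rho^2),
\end{equation}
where $\partial_t^2u$ is estimated from the equation.
Take $C_\ast$ large, $\rho:=2C_\ast\varepsilon$, and $\varepsilon$ small.
By \eqref{eq.jump2} and \eqref{eq.endpoint}, $\Phi$ maps $\mc B'_\rho$ into itself.

To check continuity, let $h_i\to h$ in $\mc B'_\rho$.
The sources $\mc N(h_i,\nabla h_i)$ and the corresponding $q_j$ are bounded in $L^\infty H^{m-1}$ and $\mc H^{m-1}$, and they converge with one derivative less.
By uniqueness for the limiting linear problem, $f_{h_i}\wto f_h$.
Since $\mc R_h$ is admissible, the controls converge weakly.
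So every limit point of $\Phi(h_i)$ in the compact set $\mc B'_\rho$ solves the linear problem that defines $\Phi(h)$.
Hence $\Phi(h_i)\to\Phi(h)$.

Schauder's theorem now gives $h\in\mc B'_\rho$ with $\Phi(h)=h$.
This $h$ solves \eqref{eq.reduced} on each slab.

\subsection{Recovery of the Einstein Equations}

At the fixed point, \eqref{eq.jump2} reads
\[
\mc C_j(h[t_j^+])=\chi\,\mc C_j(h[t_j^-])\quad\text{on }\Omega_2 .
\]
For $j=0$, the right side vanishes by \eqref{eq.initial}.
Suppose that it vanishes for some $j$.
Then $\Upsilon[t_j^+]=0$ on $\Omega_2$.
By (R3) and finite speed of propagation, $\Upsilon=0$ on $[t_j,t_{j+1}]\times\Omega_1$.
Since $\chi$ is supported in $\Omega_1$, the right side also vanishes for $j+1$.

The Cauchy data of $h$ do not jump on $\Omega$.
Thus $h$ solves \eqref{eq.reduced} on all of $\mc U$ with $\Upsilon=0$, and $g=\og+h$ is a vacuum cylinder.
Differentiating \eqref{eq.reduced} in time gives $|h|_m\lesssim\varepsilon$.
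Moreover, $h[0]=U_-$ on $\Omega$.

It remains to identify the final data.
By Lemma \ref{thm.repair}(i) and the inverse function theorem, $(\Pi,\mc C_J)$ is a diffeomorphism between neighborhoods of zero in $\mc H^m(\Omega)$ and in $Z\times\mc H^{m-1}(\Omega)$.
Hence the small solutions $U$ of
\[
\mc C_J(U)=0,\qquad\Pi_0U=\Pi_0U_+
\]
form a smooth family with $d:=\dim(Z/Z_0)$ parameters.
By (R1), they induce data sets.
This family contains $U_+$, and by \eqref{eq.endpoint} it contains $h[T]|_\Omega$.
This proves Theorem \ref{thm.smooth}.

Under the hypotheses of Theorem \ref{thm.main}, Proposition \ref{thm.uc} gives $\Pi_0=\Pi$.
The family is then a single point, so $h[T]|_\Omega=U_+$.
This proves Theorem \ref{thm.main}.\qed

\section{Consequences and Applications}\label{sec.app}

\subsection{Sharpness of the Control Time}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
Let $\sigma$ be the given geodesic, and suppose that $\og$ is exactly controllable.
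Let $V\in Z$, and let $v$ solve $Pv=0$ near $\{T\}\times\Omega$ with $v[T]=V$.
Then $\delta v=0$, so $v$ solves the linearized Einstein equations.

\emph{Step 1: $v$ is microlocally pure gauge along $\sigma$.}
By Lemma \ref{thm.repair}(i), $V$ is tangent to a curve of solutions of $\mc C_J=0$.
Join $\mc D_-[\og]$ to the corresponding data sets by cylinders $g_s$ as in \eqref{eq.goal}.
Along a sequence $s\to0$, the quotients $s^{-1}(g_s-\og)$ converge in $C^3(\mc U)$ to a solution $u$ of the linearized Einstein equations.

The linearized fundamental forms of $u$ vanish at $t=0$, and those of $u-v$ vanish at $t=T$.
By local uniqueness for the linearized equations, $u$ is pure gauge near $\sigma(0)$, and $u-v$ is pure gauge near $\sigma(T)$.

Solve $QX=\delta u$ near $\sigma$, and put $u':=u-\mc KX$.
Then $\delta u'=0$ and $Pu'=0$ near $\sigma$.
Near a point $\sigma(t')$ with $t'>0$ small, we have $u'=\mc KX'$, and so $QX'=0$.
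Cutting off its Cauchy data at $t'$, we may take $X'$ to solve $QX'=0$ globally.
Then $u'-\mc KX'$ is annihilated by $P$ near $\sigma$ and vanishes near $\sigma(t')$.
By propagation of singularities \cite{Den}, it is microlocally smooth at the covectors dual to $\dot\sigma$.
Hence, for $t<T$ close to $T$, we have $v=\mc KY$ for some $Y$, modulo a field that is microlocally smooth at these covectors.

\emph{Step 2: some $V\in Z$ violates this.}
Near $\sigma(T)$, choose a function $\varphi$ with $d\varphi$ null, such that along $\sigma$ we have $\varphi=0$ and $\nabla\varphi$ parallel to $\dot\sigma$.
Choose a smooth symmetric tensor $e$, supported near $\sigma$, with
\[
2\nabla_{\nabla\varphi}e+(\Box\varphi)e=0,\qquad\tr e=0,\qquad e(\nabla\varphi,\cdot)=0 .
\]
Since $n\geq3$, we can arrange that along $\sigma$, $e$ is not the symmetric product of $d\varphi$ with a covector.
All of these algebraic conditions are preserved by the transport equation.

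Let $v_0:=\varphi_+^me$, where $\varphi_+=\max(\varphi,0)$.
Then $Pv_0=\varphi_+^mPe$ and $\delta v_0=\varphi_+^m\delta e$, so $C_Jv_0[T]\in\mc H^m$.
By Lemma \ref{thm.repair}(i), with $m+1$ in place of $m$, there is $V\in Z$ with $V-v_0[T]\in\mc H^{m+1}(\Omega)$.
The energy estimate gives $v-v_0\in H^{m+1}$ near $\sigma(T)$.

Let $\mc L$ be the linearized Riemann curvature operator.
The kernel of its principal symbol at $d\varphi$ consists exactly of the symmetric products of $d\varphi$ with covectors.
Hence $\mc Lv$ equals $\varphi_+^{m-2}$ times a tensor that is nonzero on $\sigma$, modulo $H^{m-1}$.
So $\mc Lv$ is not microlocally $H^{m-1}$ at $d\varphi$ along $\sigma$.

On the other hand, $\mc K$ has injective symbol, so the field $Y$ from Step 1 is microlocally $H^{m+1}$.
Since $\mc L\mc KY$ is the Lie derivative of the background curvature along $Y$, it is microlocally $H^m$.
This is a contradiction.
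\end{proof}

\begin{proof}[Proof of Corollary \ref{thm.mink}]
The flow of a timelike vector field tangent to the boundary identifies the region with $[\tau_-,\tau_+]\times\bar B$.
For $x\in\bar\Omega_{\tau_-}$ and $y\in\bar\Omega_{\tau_+}$, we have
\[
|x-y|\leq R_-+R_+<\tau_+-\tau_- .
\]
So the GCC holds, and Theorem \ref{thm.main} applies.
A static convex cylinder satisfies the GCC if $T>\operatorname{diam}\Omega$.
If $T<\operatorname{diam}\Omega$, then $\Omega$ contains a closed segment of length $T$, and Theorem \ref{thm.sharp} applies.
\end{proof}

\subsection{Large Data}

We first show that vacuum cylinders can be concatenated.

\begin{lemma}\label{thm.concat}
Let $r\geq2$, and let $g_1,g_2$ be $C^{r+4}$ vacuum cylinders with $\mc D_+[g_1]=\mc D_-[g_2]$.
Then there is a $C^r$ vacuum cylinder that agrees with $g_1$ near its initial slice and with $g_2$ near its final slice.
\end{lemma}

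\begin{proof}
Place the cylinders over $[-1,0]$ and $[0,1]$.
Let $\phi_s$ be the flow of a vector field on $\bar\Omega$ that points strictly inward at the boundary.
Set $F(t,x):=(t,\phi_{s(t)}(x))$, where $0\leq s\in C_c^\infty(-1,1)$ is small in $C^1$ and $s(0)>0$.
Then $\partial_tF$ is timelike on both sides of $t=0$.

Near $\{0\}\times\Omega$, use the Gaussian normal coordinates of $g_1$ on one side and those of $g_2$ on the other.
In these coordinates, both metrics have the form $-d\tau^2+\gamma_\tau$.
The vacuum equations determine the $\tau$-derivatives of $\gamma_\tau$ at $\tau=0$ from the common data set.
So the two metrics join to form a $C^r$ vacuum metric.

In the same coordinates, $F$ is continuous, and it is $C^{r+2}$ on each side.
Mollify $F$ in $t$ near $t=0$.
This changes $\partial_xF$ only slightly.
It replaces $\partial_tF$ by a vector close to a convex combination of future timelike vectors.
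The pullback of the metric by the mollified map is therefore the desired cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.large}]
Let $g_\pm$ be the two cones.
Since $\Lambda=0$, the metrics with components $g^\lambda_\pm(z):=g_\pm(\lambda z)$ are vacuum.
As $\lambda\to0$, they converge smoothly to the constant metrics $g_\pm(0)$.
Choose linear isometries from these constant metrics to Minkowski spacetime that preserve the orientations of time and space and take $\{t=\pm1\}$ to $\{t=\pm a_\pm\}$, with $a_\pm>0$.
The two bases are then parametrized by orientation-preserving affine maps $L_\pm:\bar B\to\R^n$.
Since the cones are timelike, $\sup|L_\pm|<a_\pm$.

Join $L_-$ to $L_+$ by a smooth path of invertible affine maps $L_t$, for $-a_-\leq t\leq a_+$, such that $|\partial_tL_t|<1$ on $\bar B$.
This is possible because we can shrink $L_-$ by an arbitrarily large factor within a fixed time less than $a_-$.
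We then deform it into a small multiple of $L_+$, and finally expand.

The result is a flat cylinder whose initial and final data are those of $g_\pm(0)$ on the two bases.
It satisfies the GCC, since $|L_-x-L_+y|<a_-+a_+$ for all $x,y\in\bar B$.
Apply Theorem \ref{thm.main} with $m$ large.
For small $\lambda$, we obtain a $C^{r+8}$ vacuum cylinder joining the base data of $g^\lambda_-$ to those of $g^\lambda_+$.
After multiplication by $\lambda^2$, it joins the data of $g_-$ on $\{t=-\lambda\}$ to the data of $g_+$ on $\{t=\lambda\}$.

The truncated cones $\lambda\leq|t|\leq1$ are themselves vacuum cylinders, in the coordinates $(t,x/|t|)$.
Two applications of Lemma \ref{thm.concat} complete the proof.
\end{proof}

\begin{remark}\label{rmk.converse}
Conversely, suppose that a $C^{r+4}$ vacuum cylinder joins a data set to the flat data on the unit ball.
Attaching a flat cone, as in Lemma \ref{thm.concat}, shows that this data set is the base of a contracting vacuum cone of class $C^r$.
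Thus, up to a finite loss of derivatives, the data on a ball that can be steered to flat space are exactly those that can be contracted to a regular point.
\end{remark}

\end{document}
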